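\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=.75in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Od}{O}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\blkdiag}{blkdiag}

\begin{document}
\title{\bf The Exact Tightness Threshold of Semidefinite Relaxation\\ for High-Dimensional Orthogonal Group Synchronization}
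\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At what noise level does semidefinite relaxation stop computing the maximum likelihood estimator? We study this question for the recovery of $n$ orthogonal $d\times d$ matrices from their pairwise products under Gaussian noise of strength $\sigma$. The best published guarantee requires $\sigma\lesssim\sqrt n/(d+\sqrt{d\log n})$, and tightness has been conjectured up to $\frac12\sqrt{n/d}$, modulo logarithms. We locate the phase transition exactly when $C\log n\le d\ll n/\log n$. It occurs at $\sigma=\kappa_*\sqrt{n/d}$, where $\kappa_*\approx0.45398$ is an explicit algebraic number. Below this level the relaxation is tight with high probability, the error of the estimator is given by a cubic equation, and the Burer--Monteiro factorization of rank $O(d)$ has no spurious second-order critical points. Above it the relaxation overshoots the optimal value by a constant fraction. The proof combines a leave-$k$-out analysis in operator norm with the observation that, given the estimator and its Lagrange multipliers, the dual certificate is a monotone log-concave tilt of a Gaussian matrix.
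\end{abstract}

\section{Introduction}
In orthogonal group synchronization one estimates matrices $O_1,\dots,O_n$ in the orthogonal group $\Od(d)$ from the measurements
\begin{equation}\label{eq:model}
A_{ij}=O_iO_j^\top+\sigma W_{ij},
\end{equation}
where the blocks $W_{ij}=W_{ji}^\top$, $i<j$, have independent standard normal entries. This is the standard test model for alignment problems in computer vision, robotics and cryo-electron microscopy.

The maximum likelihood estimator (MLE) solves a nonconvex program that is NP-hard in the worst case. Yet at small noise its semidefinite (SDP) relaxation is \emph{tight}: the SDP solution has rank $d$ and gives the MLE exactly. The natural measure of noise is
\[
\kappa:=\sigma\sqrt{d/n},
\]
since the signal matrix has norm $n$ and the noise matrix has norm about $2\kappa n$. We ask two questions:
\begin{center}
\emph{At which value of $\kappa$ does the relaxation cease to be tight?}\\[3pt]
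\emph{Does a low-rank method succeed all the way up to that value?}
\end{center}
We answer both when $d$ is at least a large multiple of $\log n$ and $d\log d=o(n)$. The transition takes place at $\kappa_*\approx0.45398$. There the noise has more than ninety percent of the norm of the signal, and every block of the MLE is at a constant distance from the truth in operator norm. The threshold is therefore out of reach of perturbation arguments around the ground truth.

\subsection{Related works}
Semidefinite relaxation was applied to angular synchronization by Singer~\cite{S11}. For $d=1$, it recovers the ground truth up to the sharp level $\sigma\sim\sqrt{n/(2\log n)}$~\cite{B18}. For continuous groups the MLE differs from the ground truth and has no closed form, which makes tightness harder to prove. Bandeira, Boumal and Singer~\cite{BBS17} proved it for phases when $\sigma\lesssim n^{1/4}$. Zhong and Boumal~\cite{ZB18} reached $\sigma\lesssim\sqrt{n/\log n}$ by a leave-one-out analysis of the generalized power method; see also~\cite{Z25}.

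For $\Od(d)$, Ling~\cite{L23} proved tightness when $\sigma\lesssim n^{1/4}d^{-3/4}$ and conjectured that it holds for $\kappa<1/2$, modulo a logarithmic factor. His simulations with $d=3$ and $d=5$ showed tightness for $\kappa<0.35$. Our starting point is his subsequent paper~\cite{L22}. It proves tightness, and linear convergence of the generalized power method, for
\[
\kappa\lesssim\frac1{\sqrt d+\sqrt{\log n}},
\]
and asks whether the factor $\sqrt d$ can be removed. Recent accounts~\cite{L26a,PHCH26} still quote this bound. Other work treats subgroups and incomplete data~\cite{LYS23,ZWS21}, minimax rates~\cite{GZ23}, and the landscape of the Burer--Monteiro factorization~\cite{BM03,BVB20,L26a,L26b}. Javanmard, Montanari and Ricci-Tersenghi~\cite{JMR16} used the cavity method to predict the behavior of the relaxation at constant signal-to-noise ratio for signs and phases. For $d=1$ and pure noise, its value was found in~\cite{MS16}.

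Several of our tools come from elsewhere. Removing blocks to create independence is the leave-one-out, or cavity, idea of~\cite{ZB18,L22,JMR16}. Conditioning a random Hessian on a critical point is the Kac--Rice method~\cite{ABC13}. Kac--Rice and Gaussian comparison arguments were used to prove local convexity of the TAP free energy in~\cite{CFM23,C24}. Our lower bound on the SDP value uses Bolthausen's conditioning~\cite{Bo14} in the incremental form of~\cite{M19,Se24}. The cubic curve in Section~\ref{ss:ginibre} is that of Gaussian matrices with an external source~\cite{BK04}.

Our contribution is the exact threshold, proved in both directions. In the range of $d$ above, it settles the question of~\cite{L22} on the tightness of the relaxation. It also shows that the conjecture of~\cite{L23} holds there with no logarithm, but with a constant smaller than $1/2$. The main new step handles the dependence between the Lagrange multipliers and the noise. We show that, once the MLE and the multipliers are given, this dependence can only improve the spectral gap of the certificate, in the sense of convex order.

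\subsection{Organization}
Section~\ref{s:prelim} sets up the optimization programs and lists the results we quote. Section~\ref{s:main} states the main theorems, and Section~\ref{s:proof} proves them.

\subsection{Notation}
Put $N=nd$. The $d\times d$ blocks of an $N\times d$ matrix $X$ are $X_i$ or $[X]_i$, and $\Od(d)^n$ is the set of such matrices with orthogonal blocks. We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $\lambda_j$ for the $j$th \emph{smallest} eigenvalue. For a $d\times d$ matrix $H$, let $\tau(H)=d^{-1}\Tr H$ and $|H|=(HH^\top)^{1/2}$. If $H$ is invertible, $\PP(H)=|H|^{-1}H$ is its polar factor. A \emph{Ginibre matrix} is a $d\times d$ matrix with independent $\mathcal N(0,1/d)$ entries. A \emph{GOE matrix} of size $N$ is symmetric with independent $\mathcal N(0,(1+1_{x=y})/N)$ entries on and above the diagonal.

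\section{Preliminaries}\label{s:prelim}
Write~\eqref{eq:model} as $A=OO^\top+\sigma W\in\RR^{N\times N}$. The diagonal blocks of $A$ add the same constant to all objectives below, so we take $W/\sqrt N$ to be a GOE matrix. The MLE $\widehat O$ and the relaxation are given by
\begin{align}
\OPT&=\max\{\lag A,SS^\top\rag:\ S\in\Od(d)^n\},\label{def:mle}\\
\SDP&=\max\{\lag A,X\rag:\ X\succeq0,\ X_{ii}=I_d\}.\label{def:sdp}
\end{align}
For $p>d$, the Burer--Monteiro factorization is
\begin{equation}\label{def:bm}
\max\{\lag A,SS^\top\rag:\ S\in\RR^{N\times p},\ S_iS_i^\top=I_d\}.
\end{equation}
Since $S$ and $SQ$ are equivalent for $Q\in\Od(d)$, we use the distance $d_F(X,Y)=\min_{Q\in\Od(d)}\|X-YQ\|_F$.

\begin{definition}
A \emph{certificate} for $A$ is a pair $(S,\Lambda)$, with $S\in\Od(d)^n$ and $\Lambda=\blkdiag(\Lambda_1,\dots,\Lambda_n)$ symmetric, such that $L:=\Lambda-A$ satisfies $LS=0$, $L\succeq0$ and $\lambda_{d+1}(L)>0$.
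\end{definition}
If a certificate exists, then $\lag A,SS^\top-X\rag=\lag L,X\rag\ge0$ for every feasible $X$, with equality only for $X=SS^\top$. Hence $SS^\top$ is the unique solution of~\eqref{def:sdp}, $S$ is the MLE, and $\Lambda_i=[AS]_iS_i^\top$.

Besides Gaussian concentration, the Gaussian Poincar\'e inequality and standard net bounds~\cite{V18}, we use four known results.

\smallskip\noindent\emph{Perturbation of the polar factor}~\cite{Li95}. For invertible $H,H'$, in both the operator and the Frobenius norm,
\begin{equation}\label{eq:polar}
\|\PP(H)-\PP(H')\|\le\frac{2\|H-H'\|}{\sigma_{\min}(H)+\sigma_{\min}(H')}.
\end{equation}

\noindent\emph{The Sudakov--Fernique inequality}~\cite{AT07}. If two continuous Gaussian processes on a compact set have the same mean function and $\E(X_s-X_t)^2\le\E(Y_s-Y_t)^2$ for all $s,t$, then $\E\max X\le\E\max Y$.

\smallskip\noindent\emph{Harg\'e's inequality}~\cite{H04}. Let $\xi$ be a Gaussian vector, and let $\xi'$ have a log-concave density with respect to the law of $\xi$. Then $\E\phi(\xi'-\E\xi'+\E\xi)\le\E\phi(\xi)$ for every convex $\phi$.

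\smallskip\noindent\emph{Singular values of signal plus noise}~\cite{DS07}. Let $G$ be Ginibre. Let $\Theta$ be a bounded deterministic $d\times d$ matrix whose singular value distribution tends to $\nu$ as $d\to\infty$. Then the singular value distribution of $\Theta+G$ tends to a law $\mu$, and $g(z)=\int\frac z{z^2-s^2}\,d\mu(s)$ satisfies
\begin{equation}\label{eq:DS}
g(z)=\int\frac{\omega}{\omega^2-t^2}\,d\nu(t),\qquad\omega=z-g(z).
\end{equation}
We write $\mu_a$ for $\mu$ when $\Theta=aI$.

\section{Main theorems}\label{s:main}
For $a\ge1$ define
\begin{equation}\label{def:gamma}
\gamma(a)=\max_{0<x\le1}\Big\{a+\frac1{2a}-\frac{3x}2-\frac1x+\frac1{4a-x}\Big\}.
\end{equation}
This function is increasing and has a unique zero $a_*$ (Lemma~\ref{lem:gamma}). The threshold is
\begin{equation}\label{def:kstar}
\kappa_*=\frac1{a_*}-\frac1{4a_*^3}\approx0.45398,
\end{equation}
and $a_*^2\approx4.30488$ is the largest root of $200t^4-968t^3+476t^2-66t+1$.

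For $0<\kappa<3/4$, let $a=a(\kappa)>1$ solve $\kappa=1/a-1/(4a^3)$, and put
\[
m=m(\kappa)=\kappa a=1-\frac1{4a^2},\qquad m(0)=1.
\]
Thus $m$ is the largest root of $4m^2(1-m)=\kappa^2$. The function $a(\kappa)$ is decreasing, so $\kappa<\kappa_*$ exactly when $\gamma(a(\kappa))>0$.

\begin{theorem}\label{thm:tight}
There are absolute constants $C_0,c>0$ with the following property. Fix $\kappa_0<\kappa_*$, and let $n\to\infty$ with
\[
d\ge C_0\log n,\qquad d\log d=o(n),\qquad\kappa=\sigma\sqrt{d/n}\le\kappa_0.
\]
With probability at least $1-e^{-cd}$, the unique solution of~\eqref{def:sdp} is $\widehat O\widehat O^\top$, where $\widehat O$ is the MLE. It has a certificate with
\[
\delta n\le\lambda_{d+1}(L)\le\lambda_{\max}(L)\le4n,
\]
where $\delta>0$ depends only on $\kappa_0$. Moreover, all singular values of $n^{-1}O^\top\widehat O$ equal $m(\kappa)+o(1)$ in probability. In particular,
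\[
\frac1{nd}\,d_F^2(\widehat O,O)=2(1-m(\kappa))+o(1).
\]
\end{theorem}

For $d\ge C_0\log n$, the tolerated noise exceeds that of~\cite{L22} by a factor of order $\sqrt d$. As $\kappa\to0$ we have $2(1-m)\sim\kappa^2/2$, which agrees with the minimax rate that~\cite{GZ23} obtains for bounded $d$, up to the factor $(d-1)/d$. The second result shows that $\kappa_*$ cannot be increased. It needs no relation between $n$ and $d$.

\begin{theorem}\label{thm:gap}
For every fixed $\kappa>\kappa_*$ there is $c(\kappa)>0$ such that, as $n,d\to\infty$,
\[
\Pr\big(\SDP-\OPT\ge c(\kappa)\,n^2d\big)\to1.
\]
In particular, with probability tending to one, no solution of~\eqref{def:sdp} has rank $d$.
\end{theorem}

Both values are of order $n^2d$, so the gap is a constant fraction of the optimum. The constant $\kappa_*$ has the following origin. We will show that each multiplier $\Lambda_i/n$ is close to $\kappa(|aI+G_i|+\frac1{2a}I)$ for a Ginibre matrix $G_i$. The shift $1/(2a)$ is the reaction of the other blocks to block $i$. If the multipliers were independent of the noise, the bulk spectrum of $L/n$ would be a free convolution with left edge $\kappa\gamma(a)$. The two theorems say that the sign of this edge decides tightness.

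The same constant governs the low-rank approach.

\begin{corollary}\label{cor:bm}
Under the assumptions of Theorem~\ref{thm:tight}, if $p\ge8d/\delta+2$, then with probability at least $1-e^{-cd}$ every second-order critical point $S$ of~\eqref{def:bm} satisfies $SS^\top=\widehat O\widehat O^\top$. Under the assumptions of Theorem~\ref{thm:gap}, with probability tending to one, there is no $p>d$ for which~\eqref{def:bm} has a second-order critical point of rank $d$.
\end{corollary}

Some questions are not addressed here. When $d$ is a small multiple of $\log n$, we expect a single atypical block to destroy tightness before the bulk does, so that the threshold depends on $d/\log n$. The condition $d\log d=o(n)$ enters through the approximations in Lemma~\ref{lem:cavity}, and we do not know whether it is necessary. We also do not prove that the generalized power method with $p=d$ converges up to $\kappa_*$, and we do not know whether the MLE can be computed efficiently beyond $\kappa_*$.

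\section{Proofs}\label{s:proof}
Conjugate $A$ by $\blkdiag(O_1,\dots,O_n)$ and divide by $n$. From now on
\[
A=A_\kappa=\tfrac1nZZ^\top+\kappa W,\qquad Z^\top=[I_d,\dots,I_d],
\]
where $W$ is a GOE matrix. Given a certificate, let $M=Z^\top S/n$. When $M$ is invertible, we choose the unique representative of $S$ for which $M$ is symmetric positive definite.

\medskip\noindent{\bf Roadmap.} Section~\ref{ss:ginibre} computes the spectral quantities that we need. Theorem~\ref{thm:tight} is proved by raising $\kappa$ from $0$ in small steps. Section~\ref{ss:good} defines an event on which there is a certificate with a spectral gap. On this event, Section~\ref{ss:cavity} determines every block of $S$ and $\Lambda$ in operator norm. Section~\ref{ss:spectral} deduces that the gap is larger than was assumed, and Section~\ref{ss:main} closes the induction. Section~\ref{ss:converse} proves Theorem~\ref{thm:gap} and uses only Section~\ref{ss:ginibre}.

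\subsection{The shifted Ginibre matrix}\label{ss:ginibre}
\begin{lemma}\label{lem:gamma}
The maximum in~\eqref{def:gamma} is attained at the unique $x_a\in(0,1)$ with $x_a^{-2}+(4a-x_a)^{-2}=3/2$. The function $\gamma$ is continuous and strictly increasing, and $2<a_*<5/2$. The number $a_*^2$ is the largest root of the quartic stated after~\eqref{def:kstar}.
\end{lemma}
\begin{proof}
Let $\Gamma(a,x)$ be the expression in braces. It is strictly concave in $x$, its $x$-derivative is negative at $x=1$, and $\partial_a\Gamma\ge1-\frac12-\frac49>0$. Also $\gamma(2)\le\frac94-\sqrt6+\frac17<0$ and $\Gamma(\frac52,1)>0$. With $t=a^2$ and $u=ax$,
\[
2a^3x(4a-x)\,\Gamma=3u^3-(14t+1)u^2+8t(t+1)u-8t^2.
\]
At $a=a_*$ this cubic has a double root. Its discriminant is $32t^2(200t^4-968t^3+476t^2-66t+1)$. The quartic divided by $t^3$ is increasing for $t\ge4$, so the quartic has only one root there.
\end{proof}

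It follows that for $\kappa\le\kappa_*$,
\begin{equation}\label{eq:range}
a>2,\qquad m>0.93,\qquad\kappa<0.47.
\end{equation}

\begin{lemma}\label{lem:ginibre}
Let $a>1$ and $H=aI+G$ with $G$ Ginibre. As $d\to\infty$,
\begin{equation}\label{eq:moments}
\E\tau(|H|)\to a+\frac1{4a},\qquad\E\tau(\PP(H))\to1-\frac1{4a^2},\qquad\E\tau(G^\top\PP(H))\to\frac1{2a}.
\end{equation}
For $0<x\le1$, the point $z=z_a(x):=a-\frac x2-\frac1x+\frac1{4a-x}$ lies strictly to the left of the support of $\mu_a$. If $f$ is smooth, compactly supported and equal to $(s-z)^{-1}$ near that support, then
\begin{equation}\label{eq:resolvent}
\E\tau(f(|H|))\to\int\frac{d\mu_a(s)}{s-z}=x,\qquad\E\tau\big(f(|H|)\PP(H)\big)\to x-\frac x{a(4a-x)}.
\end{equation}
For $x=x_a$ we have
\begin{equation}\label{eq:edge}
\int\frac{d\mu_a(s)}{(s-z)^2}=1,\qquad\gamma(a)=z+\frac1{2a}-x.
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{eq:DS}, $\omega_0(z)=z-g(z)$ solves the cubic equation
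\[
z=\zeta(\omega):=\omega+\frac1{2(\omega-a)}+\frac1{2(\omega+a)}.
\]
Since $\zeta'(0)=1-a^{-2}>0$, the critical points of $\zeta$ are $\pm\omega_1,\pm\omega_2$ with $0<\omega_1<a<\omega_2$. The critical values $s_-=\zeta(\omega_1)$ and $s_+=\zeta(\omega_2)$ satisfy $0<s_-<s_+$. For real $z$, the cubic has nonreal roots exactly when $s_-<|z|<s_+$. Hence $\mu_a$ is supported on $[s_-,s_+]$.

Let $\omega_+(z)$ be the root that tends to $a$ as $z\to\infty$. It is a simple root in $(a,\omega_2)$ for $z>s_+$, and a simple root in $(\omega_1,a)$ for $z<s_-$. So it is analytic off $[s_-,s_+]$. It merges with $\omega_0$ at $s_+$, and therefore the boundary values of $\omega_+$ and $\omega_0$ on $(s_-,s_+)$ are complex conjugates. Thus $\omega_+$ and $g$ have the same jump across this interval. As $g$ is the Stieltjes transform of the symmetrization of $\mu_a$, comparing jumps gives
\[
\int\frac{d\mu_a(s)}{z-s}=2(\omega_+(z)-a).
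\]
For $0<x\le1$, the point $\omega=a-x/2$ is positive and has $\zeta'(\omega)<0$, so it lies in $(\omega_1,a)$. Also $\zeta(\omega)=z_a(x)$. This proves $z<s_-$ and the first part of~\eqref{eq:resolvent}. Expanding at $x=0$ shows that $\mu_a$ has mean $a+1/(4a)$. Since $\Gamma(a,x)=z_a(x)+\frac1{2a}-x$, we have $z_a'(x_a)=1$, which gives~\eqref{eq:edge}.

Next,
\[
\int\log(s-z)\,d\mu_a(s)=(a-z)x-\frac{x^2}4-\log x-\log\Big(1-\frac x{4a}\Big)-1.
\]
Indeed, the right side is stationary in $x$ when $z=z_a(x)$. So both sides have $z$-derivative $-x$, and their difference vanishes as $z\to-\infty$. At fixed $z$, the $a$-derivative of the right side is $x-x/(a(4a-x))$.

For smooth $\varphi$ with $\varphi'$ and $\varphi''$ bounded,
\[
\frac{d}{da}\E\tau(\varphi(|H|))=\E\tau\big(\varphi'(|H|)\PP(H)\big).
\]
The map $H\mapsto\Tr\varphi(|H|)$ is convex when $\varphi$ is convex and nondecreasing. This holds for $s+s^2$ and for $\varphi(s)+C(s+s^2)$ with $C$ large. Derivatives of convergent convex functions converge wherever the limit is differentiable, so we may exchange $d/da$ and the limit $d\to\infty$. Taking $\varphi'=f$ completes~\eqref{eq:resolvent}, and taking $\varphi(s)=s$ gives the second limit in~\eqref{eq:moments}. The third follows from $\tau(G^\top\PP(H))=\tau(|H|)-a\tau(\PP(H))$.
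\end{proof}

\begin{lemma}\label{lem:nuclear}
Let $F(\rho)=\int s\,d\mu_\rho(s)$. Uniformly over $\Theta$ of bounded operator norm,
\[
\E\tau(|\Theta+G|)\le F(\rho)+o(1),\qquad\rho^2=\tau(\Theta\Theta^\top).
\]
Moreover, $F(\rho)=\rho+1/(4\rho)$ for $\rho\ge1$, and $F(\rho)\le0.85+0.4\rho$ for $0\le\rho\le1$.
\end{lemma}
\begin{proof}
The function $F$ is convex, as a limit of convex functions. We have $F(0)=8/(3\pi)<0.85$ by the quarter-circle law, and $F(1)=5/4$ by~\eqref{eq:moments} and continuity. This gives the last sentence.

For the first claim, pass to a subsequence along which~\eqref{eq:DS} applies and $\rho$ converges. For $\eta>0$ put $v(\eta)=\int\frac\eta{\eta^2+s^2}\,d\mu(s)$ and $w=\eta+v$. By~\eqref{eq:DS} at $z=i\eta$ and Jensen's inequality,
\[
v=\int\frac{w\,d\nu(t)}{w^2+t^2}\ge\frac w{w^2+\rho^2},\qquad\text{that is,}\qquad\Big(1-\frac\eta w\Big)(w^2+\rho^2)\ge1.
\]
Equality holds for $\nu=\delta_\rho$, and the last expression is increasing in $w>\eta$. So for given $\rho$, the value $v(\eta)$ is smallest for $\nu=\delta_\rho$. The claim follows from $\int s\,d\mu=\frac2\pi\int_0^\infty(1-\eta v(\eta))\,d\eta$.
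\end{proof}

\subsection{Stability of a certified solution}\label{ss:good}
In Sections~\ref{ss:good}--\ref{ss:main} we work under the assumptions of Theorem~\ref{thm:tight}. We may assume $\kappa_0\ge0.05$. Set
\[
\delta=\tfrac13\min\{0.5,\ 0.05\,\gamma(a(\kappa_0))\}.
\]
Let $\cG_\kappa$ be the set of $W$ with $\|W\|\le3$ for which $A_\kappa$ has a certificate satisfying
\begin{equation}\label{def:G}
\lambda_{d+1}(L)\ge\delta,\qquad M\succeq0.9I,\qquad\Lambda\succeq0.3I,\qquad\kappa\lag Z,WS\rag\le0.2N.
\end{equation}
Define $\cG_\kappa^+\subset\cG_\kappa$ in the same way, with the constants $2\delta$, $0.92$, $0.34$, $0.15$. Both sets are compact. Our goal is the following self-improvement.

\begin{proposition}\label{prop:key}
There is an absolute $c_0>0$ such that, for large $n$ and all $\kappa\le\kappa_0$,
\[
\Pr(\cG_\kappa)\ge\tfrac12\quad\Longrightarrow\quad\Pr(\cG_\kappa\setminus\cG_\kappa^+)\le C(\kappa_0)\,ne^{-c_0d}.
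\]
\end{proposition}

Below, $C$ denotes constants that depend only on $\kappa_0$.

\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item[(a)] For $W\in\cG_\kappa$ and $X\in\Od(d)^n$, $\lag S,AS\rag-\lag X,AX\rag\ge\frac\delta2d_F^2(S,X)$.
\item[(b)] Let $\cJ\subset[n]$ and $X,X'\in\Od(d)^{\cJ}$. If $Z_\cJ^\top X$ and $Z_\cJ^\top X'$ are symmetric and $\succeq\frac n2I$, then $\|X-X'\|_F\le3d_F(X,X')$.
\item[(c)] On $\cG_\kappa$, the maps $W\mapsto S$ and $W\mapsto WS$ are $C\sqrt n$-Lipschitz in Frobenius norm.
\item[(d)] For large $N$, $\cG_\kappa^+\subset\cG_{\kappa'}$ whenever $|\kappa-\kappa'|\le N^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The left side is $\lag X,LX\rag\ge\delta(N-\|S^\top X\|_F^2/n)$. As $\|S^\top X\|\le n$, this is at least $\delta(N-\|S^\top X\|_*)=\frac\delta2d_F^2(S,X)$.

(b) Let $Q$ attain $d_F(X,X')$. The polar factors of $Z_\cJ^\top X$ and $Z_\cJ^\top X'Q$ are $I$ and $Q$. So~\eqref{eq:polar} gives $\|I-Q\|_F\le2d_F(X,X')/\sqrt n$. Now use $\|X'\|\le\sqrt n$.

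(c) Adding (a) for two matrices $W,W'\in\cG_\kappa$ gives
\[
\delta\,d_F^2(S,S')\le\lag A-A',SS^\top-S'S'^\top\rag\le2\sqrt n\,\|A-A'\|_F\,d_F(S,S').
\]
Combine this with (b), $\|W\|\le3$ and $\|S\|=\sqrt n$.

(d) Let $S'$ maximize~\eqref{def:mle} for $A'=A_{\kappa'}$. By (a) and the optimality of $S'$,
\[
\tfrac\delta2d_F^2(S,S')\le\lag A-A',SS^\top-S'S'^\top\rag\le6N^{-3/2}d_F(S,S').
\]
With the normalization of $M$, part (b) gives $\|S-S'\|_F\le CN^{-3/2}$. By first-order optimality, the blocks $\Lambda_i'=[A'S']_iS_i'^\top$ are symmetric, and $L'=\Lambda'-A'$ satisfies $L'S'=0$. Since $\|\Lambda'-\Lambda\|\le C/N$, Weyl's inequality gives $\lambda_{d+1}(L')\ge\delta$. As $L'$ has $d$ zero eigenvalues, it is positive semidefinite. The other three quantities in~\eqref{def:G}, the last divided by $N$, change by $o(1)$.
\end{proof}

Symmetry turns such Lipschitz bounds into bounds in operator norm.

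\begin{lemma}\label{lem:conc}
Let $\xi$ be a centered Gaussian vector with covariance $\preceq s^2I$, on which $\Od(d)$ acts by law-preserving linear maps. Let $\cE$ be an invariant event with $\Pr(\cE)\ge1/2$. Suppose $\varphi:\cE\to\RR^{d\times d}$ is $\ell$-Lipschitz in Frobenius norm and $\varphi(Q\cdot\xi)=Q\varphi(\xi)Q^\top$. Then, with $\bar\varphi=\E[\tau(\varphi)\mid\cE]$ and an absolute constant $C_1$,
\[
\Pr\big(\cE\cap\{\|\varphi-\bar\varphi I\|>C_1\ell s\sqrt d\}\big)\le e^{-d}.
\]
\end{lemma}
\begin{proof}
The matrix $\E[\varphi\mid\cE]$ commutes with $\Od(d)$, so it equals $\bar\varphi I$. For unit vectors $u,v$, extend $u^\top\varphi v$ to an $\ell$-Lipschitz function on the whole space. Its variance is at most $\ell^2s^2$, so its mean is within $2\ell s$ of its conditional mean on $\cE$. Apply Gaussian concentration and a union bound over $u,v$ in a $1/4$-net of the sphere.
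\end{proof}

\subsection{Leaving \texorpdfstring{$k$}{k} blocks out}\label{ss:cavity}
Assume from now on that $\Pr(\cG_\kappa)\ge1/2$. Fix a large integer $k$, independent of $n$, and put $\eps=k^{-1/2}$. We use the following conventions. The symbol $O(\eps)$ denotes a number or matrix of operator norm at most $C\eps$, with $C$ independent of $k$. Constants $C_k,c_k$ may depend on $k$. Terms $o(1)$ tend to zero in operator norm as $n\to\infty$ with $k$ fixed. An event is \emph{rare} if its probability is at most $C_kne^{-c_0d}$, where $c_0$ is absolute.

Split $[n]$ into disjoint \emph{groups} of size $k$. Fewer than $k$ indices are left over, and we cover them by one more group that overlaps the others. These indices change averages of bounded quantities over $[n]$ by $o(1)$, so we ignore them in such averages.

The set $\cG_\kappa$ is invariant under permutations of the blocks and under the action $W_{ij}\mapsto QW_{ij}Q^\top$, which sends $S_i$ to $QS_iQ^\top$. Define the deterministic numbers
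\[
\bar m=\E[\tau(S_1)\mid\cG_\kappa],\qquad\bar w=\E[\tau([WS]_1)\mid\cG_\kappa],\qquad\bar b=\bar w/\bar m.
\]
By permutation invariance and~\eqref{def:G}, we have $0.9\le\bar m\le1$, $|\bar w|\le3$ and $\kappa\bar b<0.23$. Apply Lemmas~\ref{lem:stable}(c) and~\ref{lem:conc} with $s^2=2/N$. On $\cG_\kappa$, outside a rare event, we get for every group $\cI$
\begin{equation}\label{eq:avg}
\begin{aligned}
M&=\bar mI+o(1),&\qquad\tfrac1nZ^\top WS&=\bar wI+o(1),\\
\tfrac1k\textstyle\sum_{i\in\cI}S_i&=\bar mI+O(\eps),&\tfrac1k\textstyle\sum_{i\in\cI}[WS]_i&=\bar wI+O(\eps).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:cavity}
For each group $\cI$ there are independent Ginibre matrices $(G_i)_{i\in\cI}$ and matrices $(G_i')_{i\in\cI}$ with the following properties. Conditionally on $G_i$ and on the minor of $W$ outside $\cI$, the matrix $G_i'$ is centered Gaussian with independent rows of covariance $\preceq I/d$. On $\cG_\kappa$, outside a rare event, for all groups $\cI$ and all $i\in\cI$,
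\begin{equation}\label{eq:cavity}
[WS]_i=G_i+\bar bS_i+O(\eps),\qquad[WZ]_i=\bar mG_i+G_i'+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Fix $\cI$, let $\cJ=[n]\setminus\cI$, and condition on the minor $W_{\cJ\cJ}$. The block columns $V_i=W_{\cJ i}$, $i\in\cI$, have independent $\mathcal N(0,1/N)$ entries. Each event excluded below, apart from the one in~\eqref{eq:avg}, has probability at most $C_ke^{-c_0d}$, which allows a union bound over the groups.

{\bf Step 1: The other blocks are a Lipschitz function of the field acting on them.}
For $W\in\cG_\kappa$, let $\widetilde S=SR$ be the representative for which $Z_\cJ^\top\widetilde S_\cJ$ is symmetric positive definite. By~\eqref{eq:polar}, $\|R-I\|\le Ck/n$. Put
\[
X=\widetilde S_\cJ,\qquad E=A_{\cJ\cI}\widetilde S_\cI,\qquad h(X)=\tfrac12\lag X,A_{\cJ\cJ}X\rag.
\]
Let $\mathcal C$ be the compact set of all pairs $(E,X)$ arising from matrices in $\cG_\kappa$ with the given minor. It depends only on the minor. Take $(E,X),(E',X')\in\mathcal C$ and test Lemma~\ref{lem:stable}(a) at the point $(\widetilde S_\cI,X')$. With Lemma~\ref{lem:stable}(b) and $\delta'=\delta/36$, this gives
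\begin{equation}\label{eq:growth}
h(X)+\lag E,X\rag\ge h(X')+\lag E,X'\rag+\delta'\|X-X'\|_F^2.
\end{equation}
Define the $2\delta'$-strongly convex function
\[
\psi(Y)=\max_{(E,X)\in\mathcal C}\big\{-h(X)+\lag E,Y-X\rag+\delta'\|Y-X\|_F^2\big\}.
\]
By~\eqref{eq:growth}, $\psi(X)=-h(X)$ and $E\in\partial\psi(X)$ for every $(E,X)\in\mathcal C$. Let $\Psi$ be the gradient of the convex conjugate of $\psi$. It is defined everywhere, is $1/(2\delta')$-Lipschitz, depends measurably on the minor, and satisfies $\Psi(E)=X$ on $\mathcal C$. If $\mathcal C$ is empty, take $\Psi=0$.

{\bf Step 2: The reaction term.}
For $Q\in\Od(d)^\cI$, the family $(V_iQ_i)_{i\in\cI}$ is exchangeable and its law does not depend on $Q$. Hence we can define
\[
X_0=\E\,\Psi\Big(\kappa\sum_{i\in\cI}V_iQ_i\Big),\qquad\Xi_Q=\Psi\Big(\kappa\sum_{i\in\cI}V_iQ_i\Big)-X_0,\qquad B=\E\,(V_iQ_i)^\top\Xi_Q,
\]
where $X_0$ and $B$ depend only on the minor. We claim that, with probability at least $1-e^{-c_kN}$,
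\begin{equation}\label{eq:reaction}
\|V_i\|\le2,\qquad\|\Xi_Q\|\le C_k,\qquad\|(V_iQ_i)^\top\Xi_Q-B\|\le\eps\qquad\text{for all }i\text{ and }Q.
\end{equation}
Fix $i$, $Q$ and unit vectors $u,v\in\RR^d$. The vectors $y=V_iQ_iu$ and $y'=\Xi_Qv$ are centered and are $C_k$-Lipschitz functions of $(V_j)$. The Poincar\'e inequality, applied to each coordinate, gives $\E\|y\|^2+\E\|y'\|^2\le C_k$. For fixed $t>0$, each of the norms $\|y'\|$ and $\|y\pm y'\|$ is within $t$ of its root mean square, except with probability $2e^{-c_kt^2N}$. Since $4\lag y,y'\rag=\|y+y'\|^2-\|y-y'\|^2$, it follows that $\lag y,y'\rag$ is within $C_kt$ of $u^\top Bv$.

Now take a union bound over $u,v$ in a $1/4$-net and over $Q$ in a $t$-net for the Frobenius norm. The number of points is at most $9^{2d}(C_k\sqrt d/t)^{kd^2}=e^{o(N)}$, because $d\log d=o(n)$. When all $\|V_i\|\le2$, the map $Q\mapsto\Xi_Q$ is $C_k$-Lipschitz in Frobenius norm. Taking $t$ small in terms of $k$ proves~\eqref{eq:reaction}.

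On $\cG_\kappa$, the field $E$ differs from $\kappa\sum_iV_i\widetilde S_i$ by $n^{-1}Z_\cJ\sum_i\widetilde S_i$, whose Frobenius norm is at most $k\sqrt{d/n}=o(1)$. So~\eqref{eq:reaction} with $Q=\widetilde S_\cI$ yields
\begin{equation}\label{eq:X0}
\|X-X_0\|\le C_k,\qquad V_i^\top X=V_i^\top X_0+\widetilde S_iB+O(\eps).
\end{equation}

{\bf Step 3: The Gaussian term.}
Write $X_0=U(X_0^\top X_0)^{1/2}$ with $U^\top U=I_d$, where $U$ depends only on the minor. Set
\[
G_i=\sqrt n\,V_i^\top U,\qquad G_i'=V_i^\top(I-UU^\top)Z_\cJ.
\]
These have the stated laws. Exclude the events that $\|G_i\|>3$, that $\|\sum_iG_i\|>3\sqrt k$, or that $\|W_{\cI\cI}\|>3\sqrt{k/n}$. Since $X^\top X=(n-k)I$, the first part of~\eqref{eq:X0} shows that the singular values of $X_0$ are within $C_k$ of $\sqrt n$. Therefore
\[
V_i^\top X_0=G_i+o(1),\qquad U^\top Z_\cJ/\sqrt n=X^\top Z_\cJ/n+o(1)=\bar mI+o(1).
\]
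The entries of $W_{\cI\cI}$ contribute $o(1)$ to $[WZ]_i$ and to $[W\widetilde S]_i$. This proves the second part of~\eqref{eq:cavity}. Since $\|B\|\le C_k$ and $\|R-I\|\le Ck/n$, it also gives
\[
[WS]_i=G_i+S_iB+O(\eps).
\]

{\bf Step 4: The matrix $B$ is nearly scalar.}
Average the last identity over $i\in\cI$ and use~\eqref{eq:avg}. We obtain $(\bar mI+O(\eps))B=\bar wI+O(\eps)$. For large $k$ this gives $B=\bar bI+O(\eps)$.
\end{proof}

Let $\cE_0=\{G:\|G\|\le3,\ G+G^\top\succeq-2.9I\}$. For Ginibre $G$, the matrix $(G+G^\top)/\sqrt2$ is GOE, and $2.9>2\sqrt2$. So $\Pr(G\notin\cE_0)\le Ce^{-c_0d}$, and we may assume that all $G_i$ lie in $\cE_0$. On $\cE_0$,
\begin{equation}\label{eq:smin}
\sigma_{\min}(tI+G)\ge t-1.45\qquad\text{for all }t.
\end{equation}
Suppose $\varphi:\cE_0\to\RR^{d\times d}$ commutes with orthogonal conjugation, is bounded by $C$ in operator norm, and is $C$-Lipschitz in Frobenius norm. Apply Lemma~\ref{lem:conc} to each group, with $s=d^{-1/2}$ and $\ell=C\eps$. Outside a rare event,
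\begin{equation}\label{eq:lln}
\frac1n\sum_{i=1}^n\varphi(G_i)=\E[\tau(\varphi(G))\mid\cE_0]\,I+O(\eps).
\end{equation}
The functions $\varphi$ used below are of this type by~\eqref{eq:polar} and~\eqref{eq:smin}. They are also uniformly Lipschitz in their scalar parameters, which range over compact sets. So the limits from Lemma~\ref{lem:ginibre} hold uniformly in those parameters.

\begin{lemma}\label{lem:blocks}
Let $H_i=mI+\kappa G_i$ with $m=m(\kappa)$. On $\cG_\kappa$, outside a rare event, for all $i$,
\begin{gather*}
S_i=\PP(H_i)+O(\eps),\qquad\Lambda_i=|H_i|+\frac{\kappa^2}{2m}I+O(\eps),\\
M=mI+O(\eps),\qquad\frac1N\lag Z,WS\rag=\frac\kappa2+O(\eps).
\end{gather*}
\end{lemma}
\begin{proof}
Let $\bar H_i=\bar mI+\kappa G_i$. From $\Lambda_iS_i=M+\kappa[WS]_i$ and~\eqref{eq:cavity},
\[
(\Lambda_i-\kappa\bar bI)S_i=\bar H_i+O(\eps).
\]
Here $\Lambda_i-\kappa\bar bI\succeq0.07I$ by~\eqref{def:G}, so the polar factor of the left side is $S_i$. Also $\sigma_{\min}(\bar H_i)>0.2$ by~\eqref{eq:range} and~\eqref{eq:smin}. Hence~\eqref{eq:polar} gives
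\[
S_i=\PP(\bar H_i)+O(\eps),\qquad\Lambda_i=|\bar H_i|+\kappa\bar bI+O(\eps).
\]

It remains to identify $\bar m$ and $\bar b$. Since $\cG_\kappa$ is not rare, all the estimates hold simultaneously for some $W$, and we can use them to compare deterministic numbers. Average the formula for $S_i$ over $i$. By~\eqref{eq:avg}, \eqref{eq:lln} and~\eqref{eq:moments},
\[
\bar m=1-\frac{\kappa^2}{4\bar m^2}+O(\eps).
\]
The function $t\mapsto t+\kappa^2/(4t^2)$ has derivative at least $0.8$ on $[0.9,1]$. So $\bar m=m+O(\eps)$.

Next, the symmetry of $W$ gives $\tau(Z^\top WS)=\sum_i\tau([WZ]_i^\top S_i)$. Conditionally on $G_i$ and the minor, $\tau(G_i'^\top\PP(\bar H_i))$ is centered Gaussian with variance at most $d^{-2}$. Outside a rare event it is at most $\eps$ in absolute value, and $\|G_i'\|\le3$. So the second part of~\eqref{eq:cavity} gives
\[
\bar w=\frac{\bar m}n\sum_i\tau\big(G_i^\top\PP(\bar H_i)\big)+O(\eps)=\bar m\cdot\frac\kappa{2\bar m}+O(\eps).
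\]
Thus $\bar w=\kappa/2+O(\eps)$ and $\bar b=\kappa/(2m)+O(\eps)$.
\end{proof}

\subsection{The spectral gap of the certificate}\label{ss:spectral}
We now know $\Lambda$, but it depends on $W$, and a single negative eigenvalue of $\Lambda-A$ would destroy tightness. The next lemma removes this dependence. Let $\mathcal T\supset\cG_\kappa$ be the event that $A$ has a certificate with $M$ invertible. We regard $L$ as a symmetric operator on the orthogonal complement $S^\perp$ of the columns of $S$.

\begin{lemma}\label{lem:tilt}
Let $\kappa>0$. Let $L_0$ and $W'$ be the compressions to $S^\perp$ of $\Lambda-ZZ^\top/n$ and of an independent GOE matrix of size $N$. For every convex function $\phi$ that is nonincreasing in the semidefinite order,
\[
\E[\phi(L)\mid\mathcal T,S,\Lambda]\le\E_{W'}\,\phi(L_0-\kappa W').
\]
\end{lemma}
\begin{proof}
Consider triples $(S,\Lambda,L)$ in which $S\in\Od(d)^n$ has $Z^\top S$ symmetric positive definite, $\Lambda$ is symmetric and block diagonal, and $L$ is positive definite on $S^\perp$ with $LS=0$. They form a manifold of dimension
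\[
(n-1)\binom d2+n\binom{d+1}2+\binom{N-d+1}2=\binom{N+1}2.
\]
By uniqueness of the certificate, the smooth map $(S,\Lambda,L)\mapsto A=\Lambda-L$ is a bijection onto the set of matrices $A$ for which $\mathcal T$ holds. We compute its Jacobian, writing $L$ in a locally smooth orthonormal basis of $S^\perp$.

Varying $L$ alone produces, isometrically, all symmetric $\dot A$ with $\dot AS=0$. Modulo this subspace, $\dot A$ is determined by
\[
\dot AS=\dot\Lambda S+L\dot S,
\]
where we used $\dot LS+L\dot S=0$. This matrix lies in $\{Y:S^\top Y\text{ is symmetric}\}$. That space is the orthogonal sum of the normal space $\{\dot\Lambda S\}$ of $\Od(d)^n$ at $S$ and the space $T_S$ of tangent vectors orthogonal to the orbit $\{SQ\}$. Varying $\Lambda$ produces the normal space. The matrix $L$ annihilates the directions along the orbit, and the admissible $\dot S$ project isomorphically onto $T_S$. Hence the differential is block triangular, and the Jacobian is a positive function of $S$ times
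\[
J(L)=\det\big(\text{the quadratic form }Y\mapsto\lag Y,LY\rag\text{ on }T_S\big).
\]
This form is positive definite, since a tangent vector annihilated by $L$ points along the orbit.

The density of $A$ is proportional to $\exp(-\frac N{4\kappa^2}\|A-ZZ^\top/n\|_F^2)$. By the change of variables formula, the conditional density of $L$ given $\mathcal T,S,\Lambda$ is proportional to
\[
\exp\Big(-\frac N{4\kappa^2}\|L-L_0\|_F^2\Big)\cdot J(L)\,1\{L\succ0\}.
\]
The first factor is the density of $L_0-\kappa W'$. The second factor is log-concave, because the quadratic form is linear in $L$. It is also nondecreasing in the semidefinite order.

Fix a unit vector $v\in S^\perp$. Under the Gaussian law, the coordinate $\lag L-L_0,vv^\top\rag$ is centered and independent of the orthogonal coordinates. The second factor is nondecreasing in this coordinate, so it can only raise its mean. Thus $\Delta:=\E[L\mid\mathcal T,S,\Lambda]-L_0\succeq0$. Monotonicity of $\phi$ and Harg\'e's inequality now give $\E\phi(L)\le\E\phi(L-\Delta)\le\E\phi(L_0-\kappa W')$.
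\end{proof}

\begin{lemma}\label{lem:gap}
Let $0.05\le\kappa\le\kappa_0$. On $\cG_\kappa$, outside a rare event, $\lambda_{d+1}(L)\ge\kappa\gamma(a)-C\eps$, where $a=a(\kappa)$.
\end{lemma}
\begin{proof}
Let $x=x_a$, $z=z_a(x)$, $\beta=\kappa(z+\frac1{2a})$ and $K=\Lambda-\beta I$. By Lemma~\ref{lem:blocks},
\[
K_i=\kappa\big(|aI+G_i|-zI\big)+O(\eps).
\]
Since $a>2$, we have $x^{-2}\ge\frac32-\frac1{49}$. So $x\le0.83$ and $a-z\ge\frac x2+\frac1x-\frac17>1.475$. With~\eqref{eq:smin} this gives, for large $k$,
\begin{equation}\label{eq:K1}
K\succeq0.02\,\kappa I\succeq10^{-3}I.
\end{equation}
For orthogonal $P$ and symmetric $Y$ we have $\tau((I-P)^\top Y(I-P))=2\tau(Y)-2\tau(YP)$. Hence~\eqref{eq:lln} and~\eqref{eq:resolvent} give
\[
\frac1N\Tr K^{-1}=\frac x\kappa+O(\eps),\qquad\frac1n(Z-S)^\top K^{-1}(Z-S)=\frac{2x}{m(4a-x)}I+O(\eps).
\]
As $2x/(m(4a-x))<1/3$, we conclude that
\begin{equation}\label{eq:K2}
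\frac1N\Tr K^{-1}\le\frac x\kappa+C\eps,\qquad K':=K-\frac1n(Z-S)(Z-S)^\top\succeq\frac K2.
\end{equation}

Conditions~\eqref{eq:K1} and~\eqref{eq:K2} involve only $(S,\Lambda)$. Fix a pair that satisfies them. For a unit vector $v\in S^\perp$ we have $Z^\top v=(Z-S)^\top v$, and therefore $v^\top L_0v=\beta+v^\top K'v$. Let $\xi\sim\mathcal N(0,I_N/N)$. The increments of $v^\top W'v$ are dominated by those of $2\lag\xi,v\rag$, so the Sudakov--Fernique inequality gives
\[
\E\lambda_{\min}(L_0-\kappa W')\ge\beta+\E\min_{v\in\RR^N}\big\{v^\top K'v-2\kappa\lag\xi,v\rag\big\}=\beta-\frac{\kappa^2}N\Tr K'^{-1}.
\]
The matrix $K'^{-1}-K^{-1}$ has rank at most $d$ and bounded norm. By~\eqref{eq:K2} and~\eqref{eq:edge}, the right side is at least $\beta-\kappa x-C\eps=\kappa\gamma(a)-C\eps$.

Apply Lemma~\ref{lem:tilt} with $\phi=\exp(-t\lambda_{\min})$, $t>0$. By Gaussian concentration,
\[
\E\big[e^{-t\lambda_{d+1}(L)}\mid\mathcal T,S,\Lambda\big]\le\exp\big(-t(\kappa\gamma(a)-C\eps)+t^2\kappa^2/N\big).
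\]
By Markov's inequality, $\lambda_{d+1}(L)<\kappa\gamma(a)-(C+1)\eps$ has conditional probability at most $e^{-N\eps^2/(4\kappa^2)}$. Integrating over the pairs that satisfy~\eqref{eq:K1} and~\eqref{eq:K2} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tight} and Corollary~\ref{cor:bm}}\label{ss:main}
\begin{proof}[\bf Proof of Proposition~\ref{prop:key}]
Choose $k$ large in terms of $\kappa_0$. On $\cG_\kappa$, outside a rare event, Lemma~\ref{lem:blocks}, \eqref{eq:range} and~\eqref{eq:smin} give
\begin{gather*}
M\succeq0.92I,\qquad\kappa\lag Z,WS\rag\le(\kappa^2/2+C\eps)N\le0.15N,\\
\lambda_{\min}(\Lambda)\ge0.93-1.45\kappa+\kappa^2/2-C\eps\ge0.34.
\end{gather*}
If $\kappa\ge0.05$, Lemma~\ref{lem:gap} gives $\lambda_{d+1}(L)\ge3\delta-C\eps\ge2\delta$. If $\kappa<0.05$, then $\lambda_{\min}(\Lambda)\ge0.85$ and $\|Z-S\|^2/n=2\|I-M\|\le0.2$. Restricting to $S^\perp$, we get $\lambda_{d+1}(L)\ge0.85-0.2-3\kappa\ge2\delta$. In both cases $W\in\cG_\kappa^+$.
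\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:tight}]
For $\kappa=0$, the pair $(Z,I)$ is a certificate with $\lambda_{d+1}(L)=1$. So $\cG_0=\{\|W\|\le3\}$, which fails with probability at most $e^{-cN}$. Pass from $0$ to $\kappa$ in at most $N^2\le n^4$ steps of size at most $N^{-2}$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:stable}(d), each step adds at most $Cne^{-c_0d}$ to the failure probability, as long as that probability is below $1/2$. With $C_0=12/c_0$, induction gives, for large $n$,
\[
\Pr(\cG_\kappa^c)\le e^{-cN}+Cn^5e^{-c_0d}\le e^{-c_0d/2}.
\]
On $\cG_\kappa$ there is a certificate with $\lambda_{d+1}(L)\ge\delta$. Outside a further rare event, Lemma~\ref{lem:blocks} gives
\[
\lambda_{\max}(L)\le\|\Lambda\|+3\kappa\le1+6\kappa+\frac{\kappa^2}{2m}+C\eps\le4.
\]
Multiplying by $n$ restores the original scale. Finally, Lemma~\ref{lem:blocks} holds for every large fixed $k$, so $\|M-mI\|\to0$ in probability. The error formula follows from $d_F^2(S,Z)=2N(1-\tau(M))$.
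\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:bm}]
Ling~\cite{L26a,L26b} proved that if a certificate satisfies $\lambda_{\max}(L)/\lambda_{d+1}(L)<(p+d-2)/(2d)$, then every second-order critical point $S$ of~\eqref{def:bm} has $SS^\top=\widehat O\widehat O^\top$. Theorem~\ref{thm:tight} bounds this ratio by $4/\delta$, which proves the first claim.

For the second, rotate a second-order critical point of rank $d$ into the form $[S,0]$. The first-order condition gives a symmetric block-diagonal $\Lambda$ with $(\Lambda-A)S=0$. The second-order condition in the directions supported on the zero columns gives $\Lambda-A\succeq0$. Then $\SDP=\OPT$, which Theorem~\ref{thm:gap} excludes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}\label{ss:converse}
Put $\lambda=1/\kappa$. In this subsection $\OPT$ and $\SDP$ refer to the matrix $\frac\lambda nZZ^\top+W$, and it suffices to show that they differ by at least $cN$. All $o(\cdot)$ terms are understood in probability as $n,d\to\infty$. We first bound $\OPT$ from above.

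\begin{lemma}\label{lem:upper}
$\OPT/N\le\sup_{\rho\ge0}\{2F(\rho)-\rho^2/\lambda\}+o(1)$.
\end{lemma}
\begin{proof}
Let $G$ be an $N\times d$ matrix with independent Ginibre blocks. For $X,X'\in\Od(d)^n$, the inequality $\|X^\top X'-nI\|_F^2\ge0$ gives
\[
\E\lag W,XX^\top-X'X'^\top\rag^2=\frac4N\big(n^2d-\|X^\top X'\|_F^2\big)\le\frac8d\big(N-\lag X,X'\rag\big)=\E\lag2G,X-X'\rag^2.
\]
Also $\frac\lambda n\|Z^\top X\|_F^2=\max_{\|\Theta\|\le\lambda}\{2\lag\Theta,Z^\top X\rag-\frac n\lambda\|\Theta\|_F^2\}$. By the Sudakov--Fernique inequality,
\[
\frac{\E\OPT}N\le\E\max_{\|\Theta\|\le\lambda}\Big\{\frac2n\sum_{i=1}^n\tau(|\Theta+G_i|)-\frac{\tau(\Theta\Theta^\top)}\lambda\Big\}.
\]
For fixed $\Theta$, the expression in braces is subgaussian with variance parameter $4/(nd^2)$. It is Lipschitz in $\Theta$ for the operator norm, and a $t$-net of the ball has at most $(3\lambda/t)^{d^2}$ points. So we may move the expectation inside the maximum at a cost $o(1)$, and then apply Lemma~\ref{lem:nuclear}. By the Poincar\'e inequality, $\OPT/N$ has variance at most $2/(nd^2)$.
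\end{proof}

To bound $\SDP$ from below, we build a feasible point by revealing $W$ on one $d$-dimensional subspace at a time.

\begin{lemma}\label{lem:chain}
Let $T$ be bounded, and let $G^0,\dots,G^T$ be independent $N\times d$ matrices with independent Ginibre blocks. For each $t\le T$, let $U^t\in\RR^{N\times d}$ be a function of $G^0,\dots,G^{t-1}$ and of an independent random seed. Suppose that, in probability,
\[
\|U^t\|=O(\sqrt n),\qquad\|n^{-1}(U^s)^\top U^t-1_{s=t}I\|_F=o(\sqrt d).
\]
Then these matrices can be coupled with a GOE matrix $W$ so that
\[
\lag U^t,WU^s\rag=\lag U^t,G^s\rag+o(N)\quad(s<t),\qquad\lag U^t,WU^t\rag=o(N).
\]
\end{lemma}
\begin{proof}
Successively project $U^t$ onto the orthogonal complement of its predecessors, and replace it by the nearest matrix in that complement with Gram matrix $nI$. By induction, this changes each $U^t$ by $o(\sqrt N)$ in Frobenius norm, and the inner products in the conclusion by $o(N)$. So we may assume $(U^s)^\top U^t=n1_{s=t}I$.

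Let $P_t$ be the projection onto the orthogonal complement of $U^0,\dots,U^t$, with $P_{-1}=I$. At stage $t$, set $P_tWU^t=P_tG^t$, and let $n^{-1}(U^t)^\top WU^t$ be a fresh $d\times d$ principal minor of a GOE matrix of size $N$. At the end, let $P_TWP_T$ be the compression of a fresh GOE matrix. By rotation invariance and backward induction on $t$, the matrix $P_{t-1}WP_{t-1}$ is a compressed GOE matrix given everything before stage $t$. So $W$ is GOE. For $s<t$ we have $P_sU^t=U^t$, which gives the first identity. Finally, $\lag U^t,WU^t\rag$ is centered with variance $2n$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $G$ be Ginibre, and let $Y=Y(G)$ be a measurable $d\times d$ matrix function that commutes with orthogonal conjugation and satisfies $\|Y\|\le1$. Suppose that $q=\E\tau(YY^\top)$ stays bounded away from $1$. Then
\begin{equation}\label{eq:lower}
\frac{\SDP}N\ge\lambda\big(\E\tau(Y)\big)^2+2\sqrt q\;\E\tau(G^\top Y)+2\sqrt{1-q}\;\E\tau\big(\sqrt{I-YY^\top}\big)-o(1).
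\end{equation}
\end{proposition}
\begin{proof}
Fix a small $\eta>0$ and a large integer $\ell$. Let $(B_r)_{0\le r\le q}$ be a $d\times d$ Brownian motion whose entries have variance $r/d$. Realize $G$ as $B_q/\sqrt q$, and let $Y_r=\E[Y\mid B_r]$. (If $q=0$, take $Y_0=0$.) By conjugation invariance, $\E Y=\E\tau(Y)I$ and $\E Y_r^\top Y_r=\chi(r)I$ for a nondecreasing function $\chi:[0,q]\to[0,q]$.

Define the nondecreasing sequence $r_0=0$, $r_{t+1}=\chi(r_t)$, and put $c_t=\sqrt{r_{t+1}-r_t}$. Let $T\le1/\eta$ be the first index with $c_T^2<\eta$. Set
\[
r=r_T,\qquad D=I-Y_rY_r^\top,\qquad\bar D=\E\tau(D)=1-r_{T+1}\ge\max\{1-q,\ 1-r-\eta\}.
\]
The martingale increments $\Delta_0=Y_0$ and $\Delta_t=Y_{r_t}-Y_{r_{t-1}}$ satisfy $\E\Delta_s^\top\Delta_t=1_{s=t}c_t^2I$.

{\bf Step 1: The frames.}
Take $n$ independent copies of this construction, one per block. Bold symbols denote the resulting $N\times d$ matrices, and $\mathbf D=\blkdiag(D_1,\dots,D_n)$. For $t<T$, let
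\[
G^t=(\mathbf B_{r_{t+1}}-\mathbf B_{r_t})/c_t,\qquad U^t=\boldsymbol\Delta_t/c_t.
\]
For $T\le t<T+\ell^2$, let $G^t$ be a new matrix of independent Ginibre blocks, and let
\[
U^t=(\mathbf D/\bar D)^{1/2}G^{t-1},
\]
except that for $t=T$ we replace $G^{t-1}$ by an independent seed with the same law.

Then $U^t$ depends only on the seed and on $G^s$ with $s<t$, and $\|U^t\|=O(\sqrt n)$. The matrix $n^{-1}(U^s)^\top U^t$ is an average of $n$ independent matrices with mean $1_{s=t}I$ and expected squared Frobenius norm $O(d)$. So Lemma~\ref{lem:chain} applies. In the same way, $\lag U^t,G^s\rag$ is within $o(N)$ of its mean.

{\bf Step 2: A feasible point.}
Split $\{T,\dots,T+\ell^2-1\}$ into $\ell$ runs of $\ell$ consecutive integers. Let $\Phi^j$ be $\sqrt{\bar D}/\ell$ times the sum of the $U^t$ in the $j$th run, and put
\[
\Phi=[\mathbf Y_r,\Phi^1,\dots,\Phi^\ell].
\]
Then $\Phi^j=(\mathbf D/\ell)^{1/2}\widetilde G^j$, where the $\widetilde G^j$ are independent of each other and of $\mathbf D$ and have independent Ginibre blocks. Therefore
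\[
\Phi_i\Phi_i^\top-I=D_i^{1/2}\Big(\frac1\ell\sum_j\widetilde G_i^j(\widetilde G_i^j)^\top-I\Big)D_i^{1/2},
\]
and $\sum_i\|\Phi_i\Phi_i^\top-I\|_F^2\le2N/\ell+o(N)$. Replace each $\Phi_i$ by the nearest matrix with orthonormal rows. This gives a feasible point of~\eqref{def:sdp}. Since $|s-1|\le|s^2-1|$ for $s\ge0$, it changes $\Phi$ by $O(\sqrt{N/\ell})$ in Frobenius norm, and the objective by $O(N/\sqrt\ell)$.

{\bf Step 3: The value of $\Phi$.}
The signal contributes at least $\frac\lambda n\|Z^\top\mathbf Y_r\|_F^2\ge\lambda N(\E\tau(Y))^2-o(N)$.

For the noise, write $\mathbf Y_r=\sum_{t<T}c_tU^t+\boldsymbol\Delta_T$, where $\|\boldsymbol\Delta_T\|_F^2\le\eta N+o(N)$. The inner product $\lag\boldsymbol\Delta_t,G^s\rag$ has mean zero for $s\ge t$. So Lemma~\ref{lem:chain} gives
\[
\frac1N\lag\mathbf Y_r,W\mathbf Y_r\rag=\frac2N\sum_{s<t<T}\lag\boldsymbol\Delta_t,c_sG^s\rag+O(\sqrt\eta)+o(1)=2\E\tau(Y_r^\top B_r)+O(\sqrt\eta)+o(1).
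\]
For $T\le s<t$, the mean of $\lag U^t,G^s\rag/N$ is $\E\tau(\sqrt D)/\sqrt{\bar D}$ if $t=s+1$, and zero otherwise. The runs contain $\ell(\ell-1)$ consecutive pairs in total. Hence
\[
\frac1N\sum_j\lag\Phi^j,W\Phi^j\rag=2\Big(1-\frac1\ell\Big)\sqrt{\bar D}\;\E\tau(\sqrt D)+o(1).
\]
Altogether,
\begin{equation}\label{eq:value}
\frac{\SDP}N\ge\lambda(\E\tau(Y))^2+2\E\tau(Y_r^\top B_r)+2\sqrt{1-r}\;\E\tau(\sqrt D)-O(\sqrt\eta+\ell^{-1/2})-o(1).
\end{equation}

{\bf Step 4: Comparison with~\eqref{eq:lower}.}
Let $Y'=Y-Y_r$ and $B'=B_q-B_r$. For any positive definite matrix $R$,
\begin{multline*}
2\tau(Y'B'^\top)+2\sqrt{1-q}\;\tau\big(\sqrt{I-YY^\top}\big)\\
\le\tau\big(R^{-1}(Y'Y'^\top+I-YY^\top)\big)+\tau\big(R(B'B'^\top+(1-q)I)\big).
\end{multline*}
If $R$ depends only on $B_r$, the conditional expectation of the right side given $B_r$ is $\tau(R^{-1}D)+(1-r)\tau(R)$. Its infimum over $R$ is $2\sqrt{1-r}\,\tau(\sqrt D)$. Moreover,
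\[
\sqrt q\;\E\tau(G^\top Y)=\E\tau(Y_r^\top B_r)+\E\tau(Y'B'^\top).
\]
So the main terms of~\eqref{eq:value} are at least those of~\eqref{eq:lower}. Now let $\eta\to0$ and $\ell\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:gap}]
We first evaluate the bound of Lemma~\ref{lem:upper}. By Lemma~\ref{lem:nuclear}, the supremum over $\rho\le1$ is at most $1.7+0.16\lambda$. For $\rho\ge1$, the function $2\rho+\frac1{2\rho}-\rho^2/\lambda$ has derivative $2\rho(\frac1\rho-\frac1{4\rho^3}-\kappa)$. So for $\lambda>4/3$ it is maximized at $\rho=a=a(\kappa)$, with value $a+\frac3{4a}$.

{\bf Case 1: $\lambda\le5/3$.}
The bound of Lemma~\ref{lem:upper} is increasing in $\lambda$. At $\lambda=5/3$ we have $1<a<3/2$, so both $a+\frac3{4a}$ and $1.7+0.16\lambda$ are less than $2$. On the other hand, Proposition~\ref{prop:lower} with $Y=0$ gives $\SDP/N\ge2-o(1)$.

{\bf Case 2: $5/3<\lambda<1/\kappa_*$.}
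Here $1<a<a_*$, and $\lambda<3$ by Lemma~\ref{lem:gamma}. Testing $\rho=3/2$ gives $a+\frac3{4a}\ge\frac{10}3-\frac9{4\lambda}$. This exceeds $1.7+0.16\lambda$ on $[5/3,3]$, by concavity and a check of the endpoints. Hence
\[
\frac{\OPT}N\le a+\frac3{4a}+o(1).
\]
Let $H=aI+G$, $x=x_a$ and $z=z_a(x)$, and take $f\ge0$ as in Lemma~\ref{lem:ginibre}. For a small fixed $t>0$, apply Proposition~\ref{prop:lower} with
\[
Y=(I-tf^2)^{1/2}\,\PP(H),\qquad f=f(|H|).
\]
By~\eqref{eq:edge}, $1-q=t+o(1)$. By~\eqref{eq:resolvent}, the last term of~\eqref{eq:lower} is $2tx+o(1)$. Expand the first two terms in $t$, using~\eqref{eq:moments} and $\lambda m=a$. Their sum is
\[
\lambda m^2+\frac1a-t\Big(\E\tau\big(H^\top f^2\PP(H)\big)+\frac1{2a}\Big)+O(t^2)+o(1).
\]
Here $\lambda m^2+\frac1a=a+\frac3{4a}$, and
\[
\E\tau\big(H^\top f^2\PP(H)\big)=\E\tau(|H|f^2)\to\int\frac{s\,d\mu_a(s)}{(s-z)^2}=x+z.
\]
By the second part of~\eqref{eq:edge},
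\[
\frac{\SDP}N\ge a+\frac3{4a}-t\gamma(a)-O(t^2)-o(1).
\]
Since $a<a_*$, we have $\gamma(a)<0$. A sufficiently small $t$ gives $\SDP-\OPT\ge cN$ with probability tending to one. Multiplying by $\kappa n$ restores the original scale.
\end{proof}

\end{document}
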